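# The temperature chaos exponent of the continuum directed random polymer

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ganguly, Ginsburg and Himwich conjectured that the free energies of the continuum directed random polymer at large inverse temperatures $\beta_1<\beta_2$, in the same noise, decouple when $\beta_2-\beta_1$ passes $\beta_1^{1/3}$. This is the Fisher–Huse exponent $1/6$ in continuum units. We prove that this exponent is correct. We also prove that $1/3$ is the critical exponent for noise sensitivity of the KPZ height function.

## 1. Results

Let $\xi$ be space-time white noise, and let $Z_\beta(s,x;t,y)$ be the fundamental solution of $\partial_tZ=\frac12\partial_y^2Z+\beta Z\xi$. As in [GGH], put

$$\mathfrak H^\xi_\beta(s,x;t,y)=\frac{2^{1/3}}{\beta^{4/3}}\Big(\log Z_\beta(s,2^{1/3}\beta^{2/3}x;t,2^{1/3}\beta^{2/3}y)-2\log\beta+\frac{(t-s)\beta^4}{24}\Big).$$

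As $\beta\to\infty$, this field converges in law, locally uniformly, to the directed landscape [DOV, Wu]. By scaling, unit time at inverse temperature $\beta$ is equivalent to time $n=\beta^4$ at inverse temperature $1$. Below, $\mathcal L$ and $\mathcal L'$ are independent directed landscapes.

Fisher and Huse [FH] predicted that a polymer of length $n$ decorrelates under a temperature change of order $n^{-1/6}$. In the present units this is the threshold $\beta_1^{1/3}$ of [GGH, Conjecture 1.6]. The best previous results, both from [GGH], are independence when $\beta_2/\beta_1\to\infty$, and stability when $\beta_2-\beta_1\ll\beta_1^{-\alpha}$ with $\alpha>27.75$.

**Theorem 1.** *Let $\beta_2>\beta_1\to\infty$.*

*(a) If $\beta_2-\beta_1=o(\beta_1^{1/3})$, then $(\mathfrak H^\xi_{\beta_1},\mathfrak H^\xi_{\beta_2})\Rightarrow(\mathcal L,\mathcal L)$.*

*(b) If $\beta_2-\beta_1\ge\beta_1^{1/3+\delta}$ for some $\delta>0$, then $(\mathfrak H^\xi_{\beta_1},\mathfrak H^\xi_{\beta_2})\Rightarrow(\mathcal L,\mathcal L')$.*

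The proof requires the corresponding result for perturbations of the disorder. In Brownian last passage percolation, the *geodesic overlap* has its transition at perturbation strength $n^{-1/3}$ [GH, Bh]. Decorrelation of the *energy* beyond that scale is listed as open in [GGH, Bh]. Noise sensitivity of last passage times was proved in [AHT]. For the partition function, rather than its logarithm, the threshold is $n^{-1}$ [GK]. We obtain the energy exponent for the KPZ equation.

**Theorem 2.** *Let $\xi,\xi'$ be jointly Gaussian white noises with correlation $\rho\in[0,1]$, and let $n=\beta^4\to\infty$. If $1-\rho\ge n^{-1/3+\delta}$ for some $\delta>0$, then $(\mathfrak H^\xi_\beta,\mathfrak H^{\xi'}_\beta)\Rightarrow(\mathcal L,\mathcal L')$. If $1-\rho=o(n^{-1/3})$, the limit is $(\mathcal L,\mathcal L)$.*

The last sentence follows from a standard argument of Chatterjee [Ch]. Theorem 1(a) is exactly the conjectured statement. Theorem 1(b) falls short of the conjecture by the factor $\beta_1^\delta$. We do not treat the lattice version of the conjecture.

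**Method.** Stability follows from a log-concavity property of the environment seen from the polymer (§3).

For chaos, we construct in §4 an operator $\Theta$ that does not depend on $\beta$ and acts on $\log Z_\beta$ almost as $\beta^2\mathcal N$, where $\mathcal N$ is the Wiener chaos degree. In §§5–6 we show that the relevant degrees are at least $n^{1/3-o(1)}$. On those degrees, $\Theta/\mathcal N$ determines $\beta^2$ to accuracy $n^{-1/6+o(1)}$. Free energies at temperatures further apart are therefore almost orthogonal. This gives a rigorous form of the link between temperature and disorder chaos suggested in [SY, dSB, GGH].

## 2. Preliminaries

Write $Z=Z_1$, let $p_t$ be the heat kernel, and put $\hat Z_\beta=Z_\beta/p_{t-s}(y-x)$. Besides standard Gaussian and Malliavin calculus, we use the following results.

**(I1)** [BC, AJRS] The field $Z_\beta$ is positive and satisfies the Chapman–Kolmogorov equation. It has the translation, reflection, shear and scaling symmetries, jointly in $\beta$. For $x<x'$, the ratio $Z(s,x';t,y)/Z(s,x;t,y)$ increases in $y$. For $t-s\le4$, all positive and negative moments of $\hat Z$ are bounded, and $\|\hat Z-1\|_{L^q}\le C_q(t-s)^{1/4}$.

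**(I2)** [Wu] $\mathfrak H_\beta^\xi\Rightarrow\mathcal L$.

**(I3)** [CG] Let $r\ge1$ and let $W$ be an independent two-sided Brownian motion. Both $X=\log Z(0,0;r,0)$ and $X=\log\int Z(0,0;r,y)e^{W(y)}dy$ satisfy $P(|X+r/24|>ur^{1/3})\le Ce^{-cu}$. For the second variable and $r<1$, (I1) gives the same bound with $r^{1/3}$ replaced by $1$.

**(I4)** [GRSS, Theorem 1.1] Let $B$ be a Brownian motion with drift $v>0$, independent of $W$. Modulo additive constants, the law of the pair $\big(W,\;W+\log\int_{-\infty}^{\,\cdot}e^{B-W}\big)$ is invariant under the KPZ equation with common noise. Its second component is a Brownian motion with drift $v$.

Throughout, $M=\log^2n$. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. All such bounds are uniform in the times, locations and deterministic functions involved. We often use that, w.o.p., a Brownian motion oscillates by at most $M|I|^{1/2}$ on every interval $I\subset[-n^2,n^2]$ with $|I|\ge1$.

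Let $\xi^{[t]}$ equal $\xi'$ before time $t$ and an independent noise afterwards. The Clark–Ocone formula gives

$$\operatorname{Cov}(X(\xi),Y(\xi'))=\rho\int E\langle D_tX(\xi),D_tY(\xi^{[t]})\rangle_{L^2(\mathbb R)}\,dt. \tag{1}$$

We mostly work with a Brownian terminal condition. Set

$$f_s(x)=\log Z(0,0;s,x),\qquad g_s(x)=\log\int Z(s,x;n,y)e^{W(y)}dy,\qquad F_W=g_0(0).$$

Up to a constant, $g_s$ is a Brownian motion independent of the noise before time $s$. The polymer $\pi$ starts at $0$ and has transition kernel

$$\kappa_{s,t}(x,y)=Z(s,x;t,y)e^{g_t(y)-g_s(x)}.$$

Let $\mu_s$ and $\mu_{s,t}$ be its one- and two-time densities, and $\langle\cdot\rangle$ its expectation. Derivatives are taken in $\xi$ only, so that

$$D_sF_W=\mu_s,\qquad D_sD_tF_W=R_{s,t}:=\mu_{s,t}-\mu_s\otimes\mu_t .$$

**Lemma 3.** *Let $s<t\le n$ and $r=\max(t-s,1)$.*

*(a) $E\,\kappa_{s,t}(x,\{|y-x|>ur^{2/3}\})\le Ce^{-cu}$. W.o.p., for all $|x|\le n^2$ at once, $\kappa_{s,t}(x,\cdot)$ gives negligible mass to $\{|y-x|>Mr^{2/3}\}$.*

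*(b) W.o.p., $|g_s-g_t+(t-s)/24|\le3Mr^{1/3}$ on $[-n,n]$.*

*(c) Every $L^q(P)$ norm of $\|\mu_s\|_3^{3/2}$, and hence of $\|\mu_s\|_2^2$, is at most $C_q(1+s^{-1/2})$. Also $E\|R_{s,t}\|_2^2\le C(1+s^{-1/2})(1+(t-s)^{-1/2})$.*

*Proof.* (a) Take $x=0$, $u\ge1$, $a=ur^{2/3}$ and $v=a/r$. Then
$$\kappa_{s,t}(0,(a,\infty))\le e^{-va}\int\kappa_{s,t}(0,y)e^{vy}dy.$$
By shear invariance, the logarithm of the integral is $v^2(t-s)/2$, plus a difference of two variables as in (I3), plus a centered Gaussian of variance at most $a$. Since $va-v^2r/2=u^2r^{1/3}/2$, the first claim follows. For the second, apply it at integers and use that $\kappa_{s,t}(x,\cdot)$ is stochastically increasing in $x$.

(b) Apply (I3) at integers and bound the oscillations of $g_s$ and $g_t$.

(c) By invariance we may extend the polymer to time $n+1$. Let $\mu^0$ be the polymer measure with the noise removed at all times within distance $1$ of $s$ or $t$. On those times it is a mixture of Brownian bridges. Hence, pointwise,
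$$\mu^0_s\le C(1+s^{-1/2}),\qquad \mu^0_{s,t}\le C(1+s^{-1/2})(1+(t-s)^{-1/2}).$$
The ratios $\mu_s/\mu_s^0$ and $\mu_{s,t}/\mu^0_{s,t}$ are quotients of averages of products of at most four factors $\hat Z$. By (I1) and Jensen's inequality, all their moments are bounded, conditionally on the remaining noise. Minkowski's inequality finishes the proof. ∎

**Lemma 4.** *Let $F=\log Z(0,0;n,0)$ and $\theta>0$. For large $n$ there is an event $\mathcal W\in\sigma(W)$ with $P(\mathcal W)\ge c_\theta>0$ and $E[(F_W-F)^2\mid\mathcal W]\le\theta^2n^{2/3}$.*

*Proof.* Put $\tilde W(y)=n^{-1/3}W(n^{2/3}y)$ and
$$\mathfrak h(y)=2^{-1/3}\big(\mathcal L(0,0;1,2^{-1/3}y)-\mathcal L(0,0;1,0)\big).$$
By (I2), Lemma 3(a) and Laplace's method, $n^{-1/3}(F_W-F)$ converges in law, jointly with $\tilde W$, to $\sup(\mathfrak h+\tilde W)\ge0$. Its square is uniformly integrable by (I3).

Let $\mathcal W$ be the event that $\tilde W(y)\le b^{-1}-b\min(|y|,1)+|y|$ for all $y$. It has positive probability. On $\mathcal W$, the supremum is at most
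$$b^{-1}+\sup_y\big(\mathfrak h(y)-b\min(|y|,1)+|y|\big).$$
This variable is independent of $W$. It tends to $0$ in $L^2$ as $b\to\infty$, by the continuity and parabolic decay of $\mathcal L$ [DOV, §10]. ∎

## 3. Stability

**Proposition 5.** *Fix $t>0$. Let $\Phi(\beta)=\log\hat Z_\beta(0,0;t,0)$ and $m(\beta)=E\Phi(\beta)$. For $0<h<\beta$,*
$$\operatorname{Var}\big(\Phi(\beta+h)-\Phi(\beta)\big)\le m(\beta)+m(\beta+h)-m(\beta-h)-m(\beta+2h). \tag{2}$$

*Proof.* We first prove (2) for an approximation. Let $x=(x_1,\dots,x_{N-1})$ be a Brownian bridge sampled at the times $it/N$. Its density is proportional to $e^{-Q(x,x)/2}$ for a bilinear form $Q$. Let $V_i$ be the noise integrated over the $i$th time step and mollified in space by a nonnegative kernel. The $V_i$ are independent stationary Gaussian processes. Put
$$\mathcal E=\sum_iV_i(x_i),\qquad \sigma^2=\sum_i\operatorname{Var}V_i(0),\qquad \Phi(\beta)=\log E_x\, e^{\beta\mathcal E-\beta^2\sigma^2/2}.$$

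Sample $V$, then sample $x$ from the Gibbs measure, and set $\tilde V_i=V_i(x_i+\cdot)$. By stationarity, the density of $(x,\tilde V)$ with respect to $dx\otimes P$ is
$$\frac{e^{-Q(x,x)/2+\beta\sum\tilde V_i(0)}}{\int e^{-Q(x+z,x+z)/2+\beta\sum\tilde V_i(z_i)}dz}=\frac{e^{\beta\sum\tilde V_i(0)}}{\int e^{-Q(z,z)/2-Q(x,z)+\beta\sum\tilde V_i(z_i)}dz}.$$
The last denominator is an integral of exponentials of affine functions of $(x,\tilde V)$. So the density is jointly log-concave.

The energy $\mathcal E=\sum\tilde V_i(0)$ is a linear coordinate. Integrate out $x$ and the Gaussian coordinates orthogonal to $\mathcal E$. By Prékopa's theorem, the law of $\mathcal E$ has a log-concave density with respect to $N(0,\sigma^2)$. The Brascamp–Lieb inequality [BL] bounds its variance by $\sigma^2$, that is,
$$\operatorname{Var}\langle\mathcal E\rangle+E\big[\langle\mathcal E^2\rangle-\langle\mathcal E\rangle^2\big]\le\sigma^2.$$
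Now $\Phi'=\langle\mathcal E\rangle-\beta\sigma^2$ and $\Phi''=\langle\mathcal E^2\rangle-\langle\mathcal E\rangle^2-\sigma^2$. The constant $\sigma^2$ cancels, and we obtain
$$\operatorname{Var}\Phi'(\beta)\le-m''(\beta).$$
Thus $m$ is concave. By Cauchy–Schwarz, the left side of (2) is at most $h\,(m'(\beta)-m'(\beta+h))$. Concavity now gives (2).

Let $N\to\infty$ and then remove the mollification. The variables $e^{\Phi(\beta)}$ converge in $L^2$ to $\hat Z_\beta$ [BC], and $E\|De^{\Phi}\|^2$ stays bounded. By the Paley–Zygmund inequality, the event $\{\Phi\ge-1,\ \|D\Phi\|\le C\}$ has probability bounded below. Since $\Phi$ is convex in the noise, Gaussian isoperimetry gives uniform Gaussian lower tails, as in [MF]. Hence $\Phi(\beta)$ converges in $L^2$, and (2) passes to the limit. ∎

*Proof of Theorem 1(a).* By (I3), $m(\beta)=-\beta^4t/24+O(\beta^{4/3})$. So (2) gives
$$\operatorname{Var}\big(\Phi(\beta_2)-\Phi(\beta_1)\big)\le C\beta_1^2(\beta_2-\beta_1)^2+C\beta_1^{4/3}=o(\beta_1^{8/3}).$$
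By shear and translation invariance, the same holds for any common endpoints at time distance $t$. The pair of fields is tight by (I2), and $\beta_2/\beta_1\to1$. In any subsequential limit, the two landscapes therefore differ at each fixed point by a deterministic constant. They have the same law, so this constant is zero. ∎

## 4. Reading the temperature from the Wiener chaos

For a bounded spatial Fourier multiplier $b(k)$, let $d\Gamma(b)$ be the operator that multiplies the kernel of the $j$th Wiener chaos by $b(k_1)+\dots+b(k_j)$. These operators commute, and $\mathcal N=d\Gamma(1)$.

Given an integer $d\ge4$, choose a smooth even function $\chi$, supported in $1\le|k|\le2$, such that
$$\frac1\pi\int\chi(k)k^{-2}dk=1,\qquad\int\chi(k)k^{-j}dk=0\quad(3\le j<d). \tag{3}$$
Define the self-adjoint operator $\Theta_K=d\Gamma(K\chi(\cdot/K))$.

**Proposition 6.** *For every $\gamma>0$ there is $d$ such that, for $K\ge n^\gamma$,*
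$$E\big|(\Theta_K-\mathcal N)F_W\big|^2\le CK^2n.$$

Let $\mathsf b$ be the operator with multiplier $K\chi(k/K)-1$. It is convolution with a signed measure of total variation at most $CK$.

### 4.1 Regularity for the delta Bose gas

Let $\mathsf H=-\frac12\Delta-\sum_{i<l}\delta(x_i-x_l)$ on $L^2(\mathbb R^m)$, defined by its form on $H^1$. The kernel of $P_t=e^{-t\mathsf H}$ is $E\prod_iZ(0,x_i;t,y_i)$ [BC]. By (I1), it is at most $C_mp_t(x-y)$ for $t\le1$.

The hyperplanes $x_i=x_l$ are called *walls*, and they cut $\mathbb R^m$ into *chambers*. Write $\epsilon_{il}=\operatorname{sgn}(x_i-x_l)$, and let $\sigma_{il}$ exchange $x_i$ and $x_l$.

**Lemma 7.** *If $u\in\operatorname{Dom}\mathsf H$, then $\partial_iu+\frac12\sum_{l\ne i}\epsilon_{il}u\in H^1$. For $\tau\le1$ and $x$ off the walls,*
$$|\partial^\alpha P_\tau u_0(x)|\le C_{m,\alpha}\,\tau^{-|\alpha|}\sum_{\sigma\in S_m}\int(1+|x-y|)^{|\alpha|}p_\tau(x-y)\,|u_0(\sigma y)|\,dy.$$

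*Proof.* Let $w=u\exp(\frac12\sum_{i<l}|x_i-x_l|)$. The delta terms cancel in $\Delta w$, so $w\in H^2_{\rm loc}$. Summing the interior elliptic estimates over unit cubes, after dividing by the exponential factor, gives the first claim.

We use the Dunkl-type operators of [Po, EOS],
$$T_i=\partial_i+\tfrac12\sum_{l\ne i}\epsilon_{il}\sigma_{il}.$$
Let $u\in\mathcal C:=\bigcap_j\operatorname{Dom}\mathsf H^j$. We check that $T_iu\in\operatorname{Dom}\mathsf H$ and $\mathsf HT_iu=T_i\mathsf Hu$.

Since $(\sigma_{il}-1)u$ vanishes on the wall $x_i=x_l$, the first claim gives $T_iu\in H^1$. The commutation is clear off the walls. Intersections of walls have zero $H^1$ capacity. So it remains to check the boundary condition near a point lying on exactly one wall, say $z:=x_a-x_b=0$.

That condition is $[\partial_zu]=-u$, where brackets denote the jump at $z=0$. The odd and even parts of $u$ satisfy Dirichlet and Robin conditions, as do those of every $\mathsf H^ju$. Hence $u$ is smooth up to the wall from each side. Continuity of $\mathsf Hu$ gives $[\partial_z^2u]=0$.

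Tangential derivatives of $u$ and permuted copies of $u$ satisfy the boundary condition. The only remaining part of $T_iu$ is, up to sign, $w(z)=u'(z)+\frac12\operatorname{sgn}(z)u(-z)$. For it,
$$w(0^\pm)=\tfrac12\big(u'(0^+)+u'(0^-)\big)=-[w'],$$
as required. Thus $T_i$ preserves $\mathcal C$ and commutes there with $P_t$.

Since $[\mathsf H,x_i]=-\partial_i$, we have $x_iP_t-P_tx_i=-\int_0^tP_{t-s}\partial_iP_s\,ds$. Therefore
$$tT_iP_t=\int_0^tP_{t-s}T_iP_s\,ds=P_tx_i-x_iP_t+\tfrac12\sum_{l\ne i}\int_0^tP_{t-s}\epsilon_{il}\sigma_{il}P_s\,ds.$$
So the kernel of $T_iP_t$ is bounded by $t^{-1}|x-y|P_t(x,y)+\frac12\sum_lP_t(x,\sigma_{il}y)$.

Writing $T_{i_1}\cdots T_{i_j}P_\tau=\prod_a(T_{i_a}P_{\tau/j})$ gives the claimed bound for products of the $T_i$. Inside a chamber, $\partial^\alpha$ is a linear combination of operators $\sigma T_{i_1}\cdots T_{i_j}$ with $j\le|\alpha|$. ∎

Fix a time slab $[s-\tau,s+\tau]$ with $\tau\le1$, and let $E_0$ average over the noise in it. For nonnegative functions $\varphi,\psi$, define
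$$\mathcal Z_\psi(z)=\iint\varphi(x)Z(s-\tau,x;s,z)Z(s,z;s+\tau,x')\psi(x')\,dx\,dx',\qquad\bar{\mathcal Z}_\psi=\int\mathcal Z_\psi(z)\,dz,$$
$$\lambda(\psi)=\iint\varphi(x)(1+|x-x'|)^{2d}p_{2\tau}(x-x')\psi(x')\,dx\,dx'.$$

**Lemma 8.** *For $m\ge2$,*
$$\Big|E_0\Big[\langle\mathcal Z_{\psi_1},\mathsf b\mathcal Z_{\psi_2}\rangle\prod_{i=3}^m\bar{\mathcal Z}_{\psi_i}\Big]\Big|\le C_{m,d}\,K^{2-d}\tau^{-d}\prod_{i=1}^m\lambda(\psi_i).$$

*Proof.* By truncation, assume that the data are bounded with compact support. Let $U=(P_\tau\varphi^{\otimes m})\,(P_\tau\bigotimes_i\psi_i)$ and $\hat U(k)=\int e^{ik(x_1-x_2)}U$. The expectation equals
$$\frac1{2\pi}\int K\chi(k/K)\hat U(k)\,dk-\int\delta(x_1-x_2)U. \tag{4}$$
Let $\|U\|$ be the sum over chambers of the $W^{d,1}$ norms of $U$. Lemma 7 and the symmetry of $\varphi^{\otimes m}$ give $\|U\|\le C\tau^{-d}\prod\lambda(\psi_i)$.

In each chamber, use the lowest coordinate and the consecutive gaps as variables. Then $|x_1-x_2|$ is a sum of gaps. Integrate by parts in these gaps one after another. Each step gains a factor $1/k$, and either differentiates $U$ or sets one gap to zero. A trace is bounded in $L^1$ by one more derivative. Stop after $d$ steps, or when all these gaps are zero. This gives
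$$\hat U(k)=\sum_{j=1}^{d-1}c_jk^{-j}+O(\|U\|\,|k|^{-d}).$$

By the first claim of Lemma 7, $\partial_1U+\sum_l\epsilon_{1l}U\in W^{1,1}$. Hence $\partial_1\partial_2U-2\delta(x_1-x_2)U\in L^1$. The Riemann–Lebesgue lemma gives $c_1=0$ and $c_2=2\int\delta(x_1-x_2)U$. By (3), only the remainder contributes to (4). ∎

### 4.2 Proof of Proposition 6

We have
$$E|d\Gamma(\mathsf b)F_W|^2=\int_0^nE\|\mathsf b\mu_s\|_2^2\,ds+2\iint_{s<t}E\langle R_{s,t},(\mathsf b\otimes\mathsf b)R_{s,t}\rangle\,ds\,dt. \tag{5}$$
By Lemma 3(c), the first term and the region $\{s\le1\}\cup\{t-s\le1\}$ contribute at most $CK^2n$.

Fix $s>1$ and $t>s+1$, and let $\tau=K^{-1/2}$. Take
$$\varphi=e^{f_{s-\tau}},\qquad\psi_y(x)=c\,Z(s+\tau,x;t,y)e^{g_t(y)},\qquad\psi=\int\psi_y\,dy,$$
with $c$ chosen so that $E_0\bar{\mathcal Z}_\psi=1$. These functions are independent of the noise in the slab, and
$$R_y:=R_{s,t}(\cdot,y)=\bar{\mathcal Z}_\psi^{-2}\big(\bar{\mathcal Z}_\psi\mathcal Z_{\psi_y}-\bar{\mathcal Z}_{\psi_y}\mathcal Z_\psi\big).$$

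In $\langle R_y,\mathsf bR_{y'}\rangle$, replace $\bar{\mathcal Z}_\psi^{-4}$ by its Taylor polynomial of degree $4d$ at $1$. Lemma 8 applies to every resulting term.

By (I1) and Jensen's inequality, the Taylor remainder is $O(\tau^d)$ in every $L^q(E_0)$. In the same norms, for any $\psi'\ge0$, we have $\|\mathcal Z_{\psi'}\|_2=O(\tau^{-1/4}\lambda(\psi'))$ and $\bar{\mathcal Z}_{\psi'}=O(\lambda(\psi'))$. Since $\lambda(\psi)\ge1$, it follows that
$$|E_0\langle R_y,\mathsf bR_{y'}\rangle|\le CK^{2-d/2}\lambda(\psi_y)\lambda(\psi_{y'})\lambda(\psi)^{4d+2}.$$

Put $Y=(1+|\pi_{s+\tau}-\pi_{s-\tau}|)^{2d}$. Because $E\hat Z=1$, we have $\lambda(\psi)=E_0[\bar{\mathcal Z}_\psi\langle Y\rangle]$. In the same way, using Minkowski and Cauchy–Schwarz,
$$\|\lambda(\psi_y)\|_{L^2(dy)}\le E_0\big[\bar{\mathcal Z}_\psi\|\mu_t\|_3^{3/4}\langle Y^4\rangle^{1/4}\big].$$
By Lemma 3(a),(c), all moments of these two quantities are $n^{o(1)}$.

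Now apply the second factor $\mathsf b$ in the variables $y,y'$. The integrand in (5) is at most $K^{3-d/2}n^{o(1)}$ in absolute value. For large $d$ this is at most $n^{-1}$. ∎

## 5. Near-maxima and coalescence

Let $f:\mathbb R\to[-\infty,\infty)$ be deterministic, and let $g$ be a Brownian motion with $0<\int e^{f+g}<\infty$ almost surely. Write $\nu^{f,g}$ for the probability measure proportional to $e^{f+g}$.

For an interval $I$ with $|I|\ge1$, put $u_I=M^2|I|^{1/2}$. Let $I^+$ be the concentric interval that is $M^5$ times longer. For $x\in I$, define
$$A_f(x,I)=\Big\{\int e^{f(z)+g(z)-g(x)}dz\le e^{u_I}\int_Ie^f\Big\},\qquad A_f^+(I)=\{\nu^{f,g}(\mathbb R\setminus I^+)\le e^{-u_I}\}.$$
By the oscillation bound, w.o.p.
$$\nu^{f,g}(I)\ge e^{-u_I/2}\ \Longrightarrow\ A_f(x,I)\ \Longrightarrow\ \nu^{f,g}(I)\ge e^{-2u_I}. \tag{6}$$
The event $A_f(x,I)$ is decreasing in the process $g-g(x)$. This process has nonnegative covariances, so it satisfies the FKG inequality [Pi].

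**Lemma 9.** *For any $f,f'$, up to a negligible error,*
$$P(A_f(x,I)\cap A_{f'}(x,I))\le n^{o(1)}P(A_f^+(I)\cap A_{f'}^+(I)).$$

*Proof.* Let $h=4u_I$ on $I$, and let $h$ decrease linearly to zero over distance $u_I^2$ on each side. Then $h$ is supported in $I^+$ and $\|h'\|_2^2=32$. If $\nu^{f,g}(I)\ge e^{-2u_I}$, then $g+h\in A_f^+(I)$, and likewise for $f'$. The Cameron–Martin density of this shift is w.o.p. at most $e^{M^{1/3}}=n^{o(1)}$. ∎

Fix $s<t$ with $r=t-s\ge1$, and take $g=g_s$. For $1\le a\le2n$, an *$a$-cell* is an interval $[x,x+a)$ with $x\in a\mathbb Z$. We call it

- *heavy* if it meets $[-n,n]$ and has $\nu^{f,g}$-mass at least $e^{-M}$;
- a *twin* if it is heavy and so is its translate by $2a$ or by $3a$;
- *split* if $\|\kappa_{s,t}(y,\cdot)-\kappa_{s,t}(y',\cdot)\|_1>n^{-10}$ for some $y,y'\in[x,x+4a]$.

The next lemma combines a twin-peaks estimate in the spirit of [GH] with comparison to stationary solutions, as in [BBS]. It holds for every $f$.

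**Lemma 10.** *The probability that some $a$-cell is*

*(i) heavy and split is at most $n^{o(1)}a^{1/2}r^{-1/3}$;*

*(ii) a twin is at most $n^{o(1)}a^{-1/2}$;*

*(iii) a twin and split is at most $n^{o(1)}r^{-1/3}$.*

*Proof.* Write $I_x=[x,x+a)$ and $A_x=A_f(x,I_x)$. Sum Lemma 9, with $f'=f$, over the cells meeting $[-n,n]$. This gives
$$\sum_xP(A_x)\le n^{o(1)}\Big(1+\sum_xE\,\nu^{f,g}(I_x^+)\Big)\le n^{o(1)}. \tag{7}$$

*Splitting.* Suppose $4a\le r^{2/3}$, and let $v=5Mr^{-1/3}$. By (I4), couple $g$ with a backward solution $g^+$ of drift $v$. Let $\kappa^+$ be its kernel from $s$ to $t$, and put $\Gamma=g_s^+-g_s$.

Let $y<y'\le y+4a$ and $z_*=y+3Mr^{2/3}$. By Lemma 3(a) and shear invariance, w.o.p. both $\kappa(y',(z_*,\infty))$ and $\kappa^+(y,(-\infty,z_*))$ are negligible for all relevant $y,y'$.

The ratio $Z(s,y';t,z)/Z(s,y;t,z)$ increases in $z$, and its $\kappa^+(y,\cdot)$-average is $e^{g_s^+(y')-g_s^+(y)}$. Hence, for $z\le z_*$,
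$$\frac{\kappa(y',z)}{\kappa(y,z)}\le\frac{e^{\Gamma(y')-\Gamma(y)}}{\kappa^+(y,[z_*,\infty))}.$$
So $\|\kappa(y,\cdot)-\kappa(y',\cdot)\|_1\le2(\Gamma(y')-\Gamma(y))$, up to a negligible error.

By (I4), $\Gamma(y)=\log\int_{-\infty}^ye^Y+\text{const}$. Here $Y=B-g$, where $B$ has drift $v$ and is independent of $g$. W.o.p., $\int_x^{x+4a}e^{Y-Y(x)}\le e^{CM\sqrt a}$. Thus, w.o.p., $I_x$ can be split only on the event
$$S_x=\Big\{\int_{-\infty}^xe^{Y(z)-Y(x)}dz\le e^{M^2\sqrt a}\Big\}.$$
By Dufresne's identity [Du], this integral is the reciprocal of a Gamma$(v)$ variable. Hence $P(S_x)\le CvM^2\sqrt a$. The event $S_x$ is increasing in $g-g(x)$, so FKG gives
$$P(A_x\cap S_x)\le n^{o(1)}a^{1/2}r^{-1/3}P(A_x). \tag{8}$$
With (6) and (7), this proves (i). When $4a>r^{2/3}$, (i) is trivial.

*Twins.* Let $\zeta=g(x+2a)-g(x+a)$. Let $\omega$ be the ramp that rises linearly from $0$ to $1$ on $[x+a,x+2a]$ and is constant on either side. Modulo constants, $g=g^\circ+\zeta\omega$, with $g^\circ$ independent of $\zeta$.

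Given $g^\circ$, the cell $I_x$ can be a twin only if $\zeta$ lies in one of two intervals of length $2M$. This has conditional probability at most $CMa^{-1/2}$.

Let $\tilde g=g^\circ+\zeta'\omega$, where $\zeta'$ is an independent copy of $\zeta$. By (6), w.o.p., if $I_x$ is heavy for $g$ then $\tilde g\in A_x$. Neither this last event nor $S_x$ depends on $\zeta$. Up to negligible errors, therefore,
$$P(I_x\text{ is a twin})\le CMa^{-1/2}P(A_x),\qquad P(I_x\text{ is a twin},\,S_x)\le CMa^{-1/2}P(A_x\cap S_x).$$
Summing and using (7) and (8) gives (ii) and (iii). When $4a>r^{2/3}$, (iii) follows from (ii). ∎

**Lemma 11.** *Let $1\le\ell\le n-1$ and $\mathbf m=(\mu_\ell[z,z+1))_{z\in\mathbb Z}$.*

*(a) For $4\le a_0\le n$, with probability at least $1-n^{o(1)}a_0^{-1/2}$, some set of at most $a_0$ coordinates of $\mathbf m$ has total mass at least $0.9$.*

*(b) Let $\mathbf m'$ be computed from $\xi'$ on $[0,\ell]$ and the same $g_\ell$. Then $E\|\mathbf m-\mathbf m'\|_2\le n^{o(1)}(1-\rho)^{1/2}\ell^{1/6}$.*

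*Proof.* We apply Lemma 10 conditionally on $f=f_s$. W.o.p., the heavy unit cells carry all but a negligible part of $\mu_s$.

Given two distinct nonadjacent heavy unit cells, take the largest dyadic scale $a$ at which their ancestors are distinct and nonadjacent. The left ancestor $[x,x+a)$ is then a twin, and $[x,x+4a]$ contains both cells. Part (a) follows by summing Lemma 10(ii) over dyadic $a\ge a_0/4$, at $s=\ell$.

For (b), put $\alpha(s)=\int\mu_s(x)\|\kappa_{s,\ell}(x,\cdot)-\mu_\ell\|_1dx$. This is nondecreasing in $s$ by the Markov property. Use Lemma 10(i) with $a=1$, and Lemma 10(iii) at all dyadic scales. By the observation above,
$$P\big(\alpha(\ell-r)>2n^{-10}\big)\le n^{o(1)}r^{-1/3}\qquad(1\le r<\ell). \tag{9}$$

We have $D_{s,x}\mu_\ell=\mu_s(x)(\kappa_{s,\ell}(x,\cdot)-\mu_\ell)$. By Cauchy–Schwarz, the derivative in the noise on $[0,\ell]$ satisfies
$$\|D\mathbf m\|^2\le C\int_0^\ell\|\mu_s\|_3^{3/2}\alpha(s)^{1/2}ds.$$
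Split the integral into the dyadic ranges $\ell-s\in[r,2r]$ and the range $\ell-s\le1$. Then (9), Lemma 3(c) and Hölder's inequality give
$$E\|D\mathbf m\|\le C+n^{o(1)}\sum_rr^{-1/3}r^{1/2}\le n^{o(1)}\ell^{1/6}.$$
Finally, rotate $\xi$ into $\xi'$, as in the Maurey–Pisier argument. This gives $E\|\mathbf m-\mathbf m'\|_2\le\arccos(\rho)\,E\|D\mathbf m\|$. ∎

## 6. Noise sensitivity

**Proposition 12.** *Let $0<\delta<1/10$, $\rho=1-n^{-1/3+\delta}$ and $\bar F=E[F_W\mid\xi]$. Then $\operatorname{Cov}(\bar F(\xi),\bar F(\xi'))=o(n^{2/3})$.*

Write $\xi=\sqrt\rho\,\xi_0+\sqrt{1-\rho}\,\xi_1$ and $\xi'=\sqrt\rho\,\xi_0+\sqrt{1-\rho}\,\xi_2$, with independent white noises $\xi_i$. Let $f_t'$ be computed from $\xi'$, and let $g^\perp$ be an independent Brownian motion. We compare two overlaps, one with independent futures and one with a common future:
$$O^\perp(t)=E\langle\mu_t,\nu^{f_t',g^\perp}\rangle,\qquad O(t)=E\langle\mu_t,\nu^{f_t',g_t}\rangle.$$
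By (1), the covariance in the proposition is $\rho\int_0^nO^\perp$.

The integral of $O$ is easy to bound. Let $F^{(j)}$ be the $j$th chaos of $F_W$ in $\xi$. If time $t$ is the $i$th of its $j$ ordered times, its contribution to $O(t)$ carries the factor $\rho^{i-1}$. Hence
$$(1-\rho)\int_0^nO(t)\,dt=\sum_{j\ge1}(1-\rho^j)E|F^{(j)}|^2\le Cn^{2/3}. \tag{10}$$
We will show that $O^\perp$ is, on average, polynomially smaller than $(1-\rho)O$.

Let $\eta>0$ be small; it will be chosen last. Put
$$\ell=n^{1-3\delta-96\eta},\qquad L=\ell^{2/3},\qquad\text{so that}\quad(1-\rho)\ell^{1/3}=n^{-32\eta}.$$
The next lemma says that, after time $\ell$, the polymer usually lies in a small set that is the same for $\xi$ and $\xi'$.

**Lemma 13.** *Let $t=s+\ell\le n$, and let $I\subset[-n,n]$ have length at most $Ln^{o(1)}$. There is a set $\mathcal H$ of measure at most $n^{15\eta}$, determined by $\xi_0|_{[s,t]}$ and $g_t$, with the following property. For each deterministic $f$ equal to $-\infty$ outside $I$,*
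$$P\Big(\int\nu^{f,g_s}(dx)\,\kappa_{s,t}(x,\mathcal H)<\tfrac34\Big)\le n^{-\eta}.$$

*Proof.* Let $a=Ln^{-3\eta}$. By Lemma 10(i), no heavy $a$-cell is split, except with probability $n^{-3\eta/2+o(1)}$. So it suffices to treat the left endpoints $x_i$ of the at most $n^{3\eta+o(1)}$ cells that meet $I$.

Let $\mathbf m_i$ be the vector of unit-cell masses of $\kappa_{s,t}(x_i,\cdot)$. Let $\bar{\mathbf m}_i$ be its conditional expectation given $\xi_0|_{[s,t]}$ and $g_t$. Define $\mathcal H$ as the union of the unit cells on which some $\bar{\mathbf m}_i$ is at least $n^{-11\eta}$. Then $|\mathcal H|\le n^{14\eta+o(1)}$.

By Lemma 11 and Markov's inequality, the following hold for each $i$, except with probability $n^{-5\eta+o(1)}$:

- $\|\mathbf m_i-\bar{\mathbf m}_i\|_2\le n^{-11\eta}$;
- at most $n^{10\eta}$ cells carry mass $0.9$ of $\mathbf m_i$.

Each cell outside $\mathcal H$ then has mass at most $2n^{-11\eta}$. Thus $\kappa_{s,t}(x_i,\mathcal H)\ge0.9-2n^{-\eta}$. Take a union bound over $i$. ∎

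*Proof of Proposition 12.* Fix $s\in[n^{1-\delta},n-\ell]$ and $t=s+\ell$. Write $f=f_s$, $f'=f_s'$ and $g=g_t$. These are independent of the noises in $[s,t]$.

The measure $\nu^{f,g}$ has the same law as $\mu_s$. By Lemma 3(a),(b), w.o.p.
$$\Big|\log\frac{\int e^{f+g_s}}{\int e^{f+g}}+\frac\ell{24}\Big|\le CM\sqrt L,\qquad\Big|\log\frac{\mu_s}{\nu^{f,g}}\Big|\le CM\sqrt L\ \text{ on }[-n,n]. \tag{11}$$

Let $\mathcal X=L\mathbb Z\cap[-2Ms^{2/3},2Ms^{2/3}]$. Let $I_j(x)$ be the interval of length $M^{5j}L$ centered at $x$. Put
$$\Sigma_j=\sum_{x\in\mathcal X}P\big(A_f(x,I_j(x))\cap A_{f'}(x,I_j(x))\big).$$
Define $\Sigma^\perp$ like $\Sigma_1$, but with $g^\perp$ in place of $g$ in the second event.

**Step 1.** We claim that, up to a negligible error,
$$\rho\int_s^tO^\perp\le n^{o(1)}L\min(\Sigma^\perp,1). \tag{12}$$

Let $G=\log\iint e^{f(x)}Z(s,x;t,y)e^{g(y)}dx\,dy$, and define $G'$ in the same way from $f',\xi',g^\perp$. By (1), the left side of (12) is $E\operatorname{Cov}(G,G'\mid f,f',g,g^\perp)$.

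Let $\mathcal A$ be the union of the events counted in $\Sigma^\perp$. By (11), (I3) and Cauchy–Schwarz, $\mathcal A$ contributes at most $CM^2L\,P(\mathcal A)$, up to a negligible error.

Off $\mathcal A$, use (1) to write the conditional covariance as an integral of overlaps over $[s,t]$. By Lemma 3(a) and (11), w.o.p. each polymer is, up to negligible mass, within distance $ML$ of an $L$-cell with two properties: its left endpoint is in $\mathcal X$, and its mass under $\nu^{f,g}$ (respectively $\nu^{f',g^\perp}$) is at least $e^{-CM\sqrt L}$.

If these neighborhoods for the two polymers intersect, then (6) implies $\mathcal A$. So off $\mathcal A$ the two densities have disjoint supports up to negligible mass. By Lemma 3(c), their expected overlap off $\mathcal A$ is negligible. This proves (12).

**Step 2.** We claim that there is $c=c(\delta)>0$, independent of $\eta$, such that
$$\Sigma^\perp\le Cn^{-c}\,\Sigma_1+Cn^{-2}. \tag{13}$$
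The reason is that a near-maximum at $x$ forces $g$ to be atypical on many scales. A common future pays this cost only once.

Fix $x\in\mathcal X$ and write $A_f=A_f(x,I_1(x))$. Let $z_1,\dots,z_T$ be the powers of $2$ in $[n^{2/3-3\delta/2},n^{2/3-\delta}]$, so that $T\asymp\delta\log n$. Put
$$\gamma_i=\frac{g(x+z_i)-g(x)}{\sqrt{z_i}},\qquad\phi_i=\frac1{\sqrt{z_i}}\log\frac{\int_{x+z_i}^{x+z_i+1}e^f}{\int_{I_1(x)}e^f}.$$
The Gaussian vector $(\gamma_i)$ has covariance matrix $2^{-|i-j|/2}$, whose operator norm is bounded.

We first bound $\phi_i$ from below. Let $f^-$ be the forward KPZ solution at time $s$, started from an independent Brownian motion with drift $-4Ms^{-1/3}$. By Lemma 3(a) and symmetry, w.o.p. its polymer ending at any $y'\le3Ms^{2/3}$ starts to the left of $0$ with probability at least $1/2$. The ratio monotonicity in (I1) then gives
$$f(y')-f(y)\ge f^-(y')-f^-(y)-\log2\qquad(y<y'\le3Ms^{2/3}).$$
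The drift over distance $z_i$ is $o(\sqrt{z_i})$, and so is $u_{I_1(x)}$. Thus, w.o.p., $\phi_i\ge b_i-1$ for all $i$, where $(b_i)$ has the same law as $(\gamma_i)$.

Call $i$ *bad* if $\phi_i<-\Lambda$. Call $f$ *regular* if at most $T/4$ indices are bad. A Gaussian tail bound for $\sum b_i^2$ shows that, for large $\Lambda=\Lambda(\delta)$, the function $f$ is regular with probability at least $1-n^{-3}$.

Let $X=\sum_i(\gamma_i-\Lambda-1)_+$ and $S=\{X\le EX/2\}$. Gaussian concentration gives $P(S)\le n^{-c}$.

Fix a regular $f$. On $A_f$, w.o.p., $\gamma_i\le1-\phi_i$ for all $i$, so only bad indices contribute to $X$. Their sum $X_{\rm bad}$ is increasing in $g-g(x)$. By FKG,
$$E_g[X_{\rm bad}\mathbf 1_{A_f}]\le\tfrac14P_g(A_f)\,EX.$$
Markov's inequality now gives $P_g(A_f)\le2P_g(A_f\cap S)$, up to a negligible error.

Given $\mathcal G=\sigma(\xi_0|_{[0,s]})$, the functions $f,f'$ are independent and identically distributed. So the term of $\Sigma^\perp$ at $x$ is
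$$E\,P(A_f\mid\mathcal G)^2\le8\,E\,P(A_f\cap S\mid\mathcal G)^2+Cn^{-3}\le8P(S)\,E\,P(A_f\mid\mathcal G,g)^2+Cn^{-3}.$$
The last step is Cauchy–Schwarz in $g$. The final expectation equals $P(A_f\cap A_{f'})$. Summing over $x$ proves (13).

**Step 3.** We claim that
$$\Sigma_1\le n^{15\eta+o(1)}O(t)+n^{-2}. \tag{14}$$

Fix $j$ and $x$. Let $I=I_{j+1}(x)$, and let $J$ be the concentric interval twice as long. By Lemma 9, it suffices to bound the probability of
$$\mathcal A^+=A_f^+(I_j(x))\cap A_{f'}^+(I_j(x)).$$

Let $g^{\rm in}$ have the increments of $g$ inside $J$ and fresh increments outside. Let $g^{\rm out}$ have the increments of $g$ outside $J$ and fresh increments inside. These are independent Brownian motions. By (6) and the oscillation bound, on $\mathcal A^+$ we have w.o.p.
$$g^{\rm out}\in A_f(x,I)\cap A_{f'}(x,I). \tag{15}$$

Condition on $f,f',g^{\rm out}$. Apply Lemma 13 with terminal condition $g^{\rm in}$ to the restrictions of $f$ and $f'$ to $I$, using the noises $\xi$ and $\xi'$ respectively. Both applications use the same set $\mathcal H$. Both succeed, except with conditional probability $2n^{-\eta}$.

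By Lemma 3(a), the two time-$t$ measures in that lemma are w.o.p. carried by $J$ up to negligible mass. They therefore change negligibly when $g^{\rm in}$ is replaced by $g$. On $\mathcal A^+$, (11) also shows that w.o.p. both unrestricted polymers give $I$ mass at least $0.9$ at time $s$.

Write $\mathcal H_x=\mathcal H\cap J$ and $\mu'_t=\nu^{f_t',g}$. Using (15), we obtain, up to a negligible error,
$$P(\mathcal A^+)\le P\big(\mu_t(\mathcal H_x)\ge\tfrac12,\ \mu_t'(\mathcal H_x)\ge\tfrac12\big)+2n^{-\eta}P\big(A_f(x,I)\cap A_{f'}(x,I)\big).$$

Now condition on $\xi_0|_{[0,t]}$, $g$ and the fresh increments. Then $\mathcal H_x$ is fixed, while $\mu_t$ and $\mu_t'$ are independent with a common mean $\bar\mu$. Moreover $E\|\bar\mu\|_2^2=O(t)$. The first probability on the right is at most
$$4E\,\bar\mu(\mathcal H_x)^2\le4n^{15\eta}E\int_J\bar\mu^2 .$$
As $x$ varies, each point lies in at most $n^{o(1)}$ of the intervals $J$. So, up to a negligible error,
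$$\Sigma_j\le n^{15\eta+o(1)}O(t)+n^{-\eta+o(1)}\Sigma_{j+1}.$$
Iterate this $\lceil5/\eta\rceil$ times and use $\Sigma_j\le n$. This proves (14).

**Conclusion.** Combine (12)–(14), integrate over $s$, and divide by $\ell$. By (10),
$$\rho\int_{2n^{1-\delta}}^{n-\ell}O^\perp\le n^{-c+15\eta+o(1)}\frac{n^{2/3}}{(1-\rho)\ell^{1/3}}+1=n^{2/3-c+47\eta+o(1)}+1.$$
Choose $\eta<\min(c,1)/200$. The range $[n-\ell,n]$ contributes at most $n^{o(1)}L$, by (12). The range $[0,2n^{1-\delta}]$ gives the same covariance for a polymer of length $2n^{1-\delta}$, which is at most $Cn^{2(1-\delta)/3}$ by (I3). All three contributions are $o(n^{2/3})$. ∎

## 7. Proofs of Theorems 1(b) and 2

**Reduction to covariances.** Malliavin derivatives of free energies are nonnegative. So (1) gives Newman's inequality [Ne]: for Lipschitz functions $\phi,\psi$ and finite families of free energies $X_a(\xi)$ and $Y_b(\xi')$,
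$$|\operatorname{Cov}(\phi(X),\psi(Y))|\le\operatorname{Lip}(\phi)\operatorname{Lip}(\psi)\sum_{a,b}\operatorname{Cov}(X_a,Y_b).$$
This includes the case $\xi'=\xi$. By (I2), asymptotic independence follows once we show that any two point-to-point free energies, one from each field, have covariance $o(n^{2/3})$.

**Approximation.** Fix $\theta>0$ and a small $\gamma>0$. With $\mathcal W$ from Lemma 4, let $\tilde F$ be the centered version of $E[F_W\mid\xi,\mathcal W]$. For large $n$, for $K\ge n^{\gamma/2}$ and $0\le\rho\le1-n^{-1/3+\gamma/2}$, we have in $L^2(P)$
$$\|\tilde F-(F-EF)\|\le\theta n^{1/3},\qquad\|(\Theta_K-\mathcal N)\tilde F\|\le C_\theta K\sqrt n,\qquad\langle\tilde F,\rho^{\mathcal N}\tilde F\rangle=o(n^{2/3}). \tag{16}$$
The first two bounds follow from Lemma 4, Proposition 6 and Jensen's inequality.

For the third, (1) shows that $\operatorname{Cov}(F_W(\xi),F_{W'}(\xi'))\ge0$ for each fixed $W,W'$. Hence the quantity is at most $P(\mathcal W)^{-2}\operatorname{Cov}(\bar F(\xi),\bar F(\xi'))$. This is increasing in $\rho$, so Proposition 12 applies.

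Translations and shears of the noise commute with $\mathcal N$ and $\Theta_K$. Thus every point-to-point free energy has an approximation of this kind.

*Proof of Theorem 2.* Suppose $1-\rho\ge n^{-1/3+\delta}$, and take $\gamma<\delta$. Letting $\theta\to0$ in (16) gives $\langle X,\rho^{\mathcal N}X\rangle=o(n^{2/3})$ for every centered point-to-point free energy $X$ of duration comparable to $n$. Cauchy–Schwarz gives the same bound for $\operatorname{Cov}(X(\xi),Y(\xi'))=\langle X,\rho^{\mathcal N}Y\rangle$. This proves independence.

For stability, Lemma 3(c) gives
$$E\big(\tilde F(\xi)-\tilde F(\xi')\big)^2\le2(1-\rho)E\|D\tilde F\|^2\le C_\theta(1-\rho)n.$$
This is $o(n^{2/3})$ when $1-\rho=o(n^{-1/3})$. Now let $\theta\to0$. ∎

*Proof of Theorem 1(b).* The case $\beta_2/\beta_1\to\infty$ is [GGH, Theorem 1.7]. By passing to subsequences, we may assume that $\beta=\beta_2/\beta_1$ is bounded. Rescale to time $n=\beta_1^4$. The inverse temperatures become $1$ and $\beta$, with
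$$\beta-1\ge n^{-1/6+\delta/4}.$$

Let $X$ and $Y$ be centered point-to-point free energies at these two inverse temperatures, with durations comparable to $n$. Take $K=n^\gamma$, with $\gamma<\delta/8$ small.

The scaling that turns $Z_\beta$ into $Z_1$ turns $\Theta_K-\beta^2\mathcal N$ into $\beta^2(\Theta_{K/\beta^2}-\mathcal N)$. So (16) provides $\tilde X$ and $\tilde Y$, within $C\theta n^{1/3}$ of $X$ and $Y$, such that
$$\|(\Theta_K-\mathcal N)\tilde X\|+\|(\Theta_K-\beta^2\mathcal N)\tilde Y\|\le C_\theta n^{1/2+\gamma}.$$

Let $\Pi$ be the projection onto chaos degrees at least $N_0=n^{1/3-\gamma}$. The third bound in (16), with $\rho=1-1/N_0$, gives $\|(1-\Pi)\tilde X\|=o(n^{1/3})$.

The operators $\Theta_K$, $\mathcal N$ and $\Pi$ commute and are self-adjoint. Therefore
$$(\beta^2-1)\langle\Pi\tilde X,\tilde Y\rangle=\langle\mathcal N^{-1}\Pi(\Theta_K-\mathcal N)\tilde X,\tilde Y\rangle-\langle\tilde X,\mathcal N^{-1}\Pi(\Theta_K-\beta^2\mathcal N)\tilde Y\rangle.$$
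Since $\|\mathcal N^{-1}\Pi\|\le1/N_0$ and $\|\tilde X\|,\|\tilde Y\|\le Cn^{1/3}$,
$$|\langle\Pi\tilde X,\tilde Y\rangle|\le\frac{C_\theta n^{1/2+2\gamma}}{\beta-1}\le C_\theta n^{2/3+2\gamma-\delta/4}=o(n^{2/3}).$$
Thus $\limsup n^{-2/3}|\operatorname{Cov}(X,Y)|\le C\theta$. Since $\theta$ is arbitrary, the two limiting landscapes are independent. ∎

## References

- [AHT] D. Ahlberg, M. Hillairet, E. Toropova, *Noise sensitivity in last-passage percolation*, arXiv:2601.05361.
- [AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *The Green's function of the parabolic Anderson model and the continuum directed polymer*, arXiv:2208.11255.
- [BBS] M. Balázs, O. Busani, T. Seppäläinen, *Local stationarity in exponential last-passage percolation*, Probab. Theory Related Fields (2021).
- [BC] L. Bertini, N. Cancrini, *The stochastic heat equation: Feynman–Kac formula and intermittence*, J. Stat. Phys. (1995).
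- [Bh] M. Bhatia, *A non-trivial dynamics on the directed landscape*, arXiv:2609.35124.
- [BL] H. Brascamp, E. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. (1976).
- [CG] I. Corwin, P. Ghosal, *KPZ equation tails for general initial data*, Electron. J. Probab. (2020).
- [Ch] S. Chatterjee, *Superconcentration and Related Topics*, Springer (2014).
- [DOV] D. Dauvergne, J. Ortmann, B. Virág, *The directed landscape*, Acta Math. (2022).
- [dSB] R. da Silveira, J.-P. Bouchaud, *Temperature and disorder chaos in low dimensional directed paths*, Phys. Rev. Lett. (2004).
- [Du] D. Dufresne, *The distribution of a perpetuity*, Scand. Actuar. J. (1990).
- [EOS] E. Emsiz, E. Opdam, J. Stokman, *Periodic integrable systems with delta-potentials*, Comm. Math. Phys. (2006).
- [FH] D. Fisher, D. Huse, *Directed paths in a random potential*, Phys. Rev. B (1991).
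- [GGH] S. Ganguly, V. Ginsburg, Z. Himwich, *Temperature chaos in directed polymers*, arXiv:2607.18194.
- [GH] S. Ganguly, A. Hammond, *Stability and chaos in dynamical last passage percolation*, Comm. Amer. Math. Soc. (2024).
- [GK] Y. Gu, T. Komorowski, *Noise sensitivity for stochastic heat and Schrödinger equation*, arXiv:2502.04587.
- [GRSS] S. Groathouse, F. Rassoul-Agha, T. Seppäläinen, E. Sorensen, *Jointly invariant measures for the Kardar–Parisi–Zhang equation*, arXiv:2309.17276.
- [MF] G. Moreno Flores, *On the (strict) positivity of solutions of the stochastic heat equation*, Ann. Probab. (2014).
- [Ne] C. Newman, *Normal fluctuations and the FKG inequalities*, Comm. Math. Phys. (1980).
- [Pi] L. Pitt, *Positively correlated normal variables are associated*, Ann. Probab. (1982).
- [Po] A. Polychronakos, *Exchange operator formalism for integrable systems of particles*, Phys. Rev. Lett. (1992).
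- [SY] M. Sales, H. Yoshino, *Fragility of the free-energy landscape of a directed polymer in random media*, Phys. Rev. E (2002).
- [Wu] X. Wu, *The KPZ equation and the directed landscape*, arXiv:2301.00547.
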